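\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\co{\colon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\bC{\mathbb{C}}
\newcommand\DD{\mathcal{D}}
\newcommand\LL{\mathcal{L}}
\newcommand\MM{\mathcal{M}}
\newcommand\id{\operatorname{id}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\PU{\operatorname{PU}}
\newcommand\DiffR{\operatorname{Diff}^\infty_+(\mathbb{R})}

\begin{document}

\title[Braid groups in $\DiffR$]{Braid groups and quasi-projective groups in the $C^\infty$ diffeomorphism group of the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

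\begin{abstract}
We show that for $n\ge7$, no finite index subgroup of the braid group $B_n$ acts faithfully on the real line by $C^\infty$ diffeomorphisms. We deduce this from a rigidity theorem: a $C^\infty$ action of a quasi-projective group on a half-open interval, with no global fixed point in the interior, is abelian or factors through the fundamental group of a hyperbolic $2$--orbifold.
\end{abstract}

\maketitle

\section{Introduction}
Let $B_n$ be the braid group on $n$ strands, and let $\DiffR$ be the group of orientation preserving $C^\infty$ diffeomorphisms of the line. A group \emph{virtually embeds} into another if one of its finite index subgroups does. Baik, Kim and Koberda proved that every right-angled Artin group embeds into $\DiffR$~\cite{BKK2016}, and they asked whether $B_n$ virtually embeds into $\DiffR$ when $n\ge4$~\cite[Question 2]{BKK2019}. We answer this question for all but three values of $n$.

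\begin{thm}\label{t:main}
For $n\ge7$, the group $B_n$ does not virtually embed into $\DiffR$.
\end{thm}

The \emph{complexity} of an orientable surface of genus $g$ with $p$ punctures and boundary components in total is $3g-3+p$. The proof of Theorem~\ref{t:main} also gives:

\begin{cor}\label{c:mcg}
The following groups do not virtually embed into $\DiffR$: the mapping class group of a surface of complexity at least five, $\Aut(F_n)$ for $n\ge4$, and $\Out(F_n)$ for $n\ge5$.
\end{cor}

Since all right-angled Artin groups act faithfully and smoothly on the line, no right-angled Artin subgroup can account for Theorem~\ref{t:main}. Our obstruction comes from algebraic geometry. A group is \emph{quasi-projective} if it is the fundamental group of a connected smooth complex quasi-projective variety. This class contains the braid groups, and it is closed under passing to finite index subgroups.

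\begin{thm}\label{t:rigid}
Let $G$ be a quasi-projective group. There are finitely many surjections from $G$ onto fundamental groups of orientable hyperbolic $2$--orbifolds, each with finitely generated kernel, such that the following holds. Every action of $G$ on $[0,1)$ by $C^\infty$ diffeomorphisms with no global fixed point in $(0,1)$ either has abelian image or factors through one of these surjections.
\end{thm}

The actions built in~\cite{BKK2016} have global fixed points. For quasi-projective groups, we obtain a converse to that construction.

\begin{cor}\label{c:raag}
For a quasi-projective group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ virtually embeds into a right-angled Artin group.
\item A finite index subgroup of $G$ embeds into $\DiffR$ with a global fixed point.
\item $G$ virtually embeds into a finite direct product of finitely generated free groups and closed orientable surface groups.
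\end{enumerate}
\end{cor}

\begin{cor}\label{c:fixed}
Let $G$ be a finite index subgroup of $B_n$ with $n\ge4$, or a lattice in $\PU(m,1)$ with $m\ge2$. Then some nontrivial element of $G$ lies in the kernel of every homomorphism $G\to\DiffR$ whose image has a global fixed point.
\end{cor}

The bound $n\ge4$ here is sharp, as $B_3$ is virtually $F_2\times\Z$. For $n=4,5,6$, we do not know whether a finite index subgroup of $B_n$ can act faithfully and smoothly on $\R$ without a global fixed point.

\subsection{Notes and references}
Baik, Kim and Koberda~\cite[Theorem 1.2]{BKK2019} showed that a mapping class group of complexity at least two has no finite index subgroup acting faithfully by $C^2$ diffeomorphisms on a compact one-manifold. We use this result for the circle. Kim, Koberda and Rivas~\cite{KKR2024} lowered the regularity for most surfaces. Both papers rely on right-angled Artin subgroups, so their methods do not apply to the line. Wu and Ye~\cite{WY2026} recently proved that $B_n$ does not virtually embed into a right-angled Artin group for $n\ge4$. Corollaries~\ref{c:raag} and~\ref{c:fixed} recover their theorem. For K\"ahler groups, the equivalence of (1) and (3) in Corollary~\ref{c:raag} is due to Py~\cite{Py2013}.

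Theorems~\ref{t:main} and~\ref{t:rigid} are false in class $C^1$, because pure braid groups are residually torsion-free nilpotent and hence act faithfully on the interval by $C^1$ diffeomorphisms~\cite{FF2003}. Theorem~\ref{t:rigid} is also false for the open interval, on which the Heisenberg group acts faithfully and smoothly~\cite{FF2003}.

The closest predecessor of Theorem~\ref{t:rigid} is due to Claudon, Loray, Pereira and Touzet~\cite{CLPT2019}, who proved a factorization theorem for representations of quasi-projective groups by formal diffeomorphisms in one variable. That theorem controls the Taylor series of an action at $0$, which may be trivial. We instead rescale the action at points tending to $0$, as in Thurston's stability theorem~\cite{Thurston1974}; see~\cite{BKKT2020} for related linearizations of actions of group extensions. Hodge theory forces certain commutators to be extremely small near $0$, and distortion estimates in the spirit of Kopell's Lemma then force them to vanish. The geometric input is due to Arapura, Artal Bartolo--Cogolludo-Agust\'in--Matei, Bauer, Deligne, Delzant and Rogov, and is recalled in the next section.

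\section{Collecting facts about pencils}\label{s:pencil}
We write $[h,k]=h^{-1}k^{-1}hk$ and $G'=[G,G]$. By the Lefschetz theorem~\cite{GM1988}, or by taking products with $\mathbb{P}^1$, every quasi-projective group is the fundamental group of a smooth quasi-projective surface. In this section we fix such a surface $X$ and put $G=\pi_1(X)$. We write $X=\bar X\setminus\DD$, where $\bar X$ is smooth and projective and $\DD=\bigcup_i\DD_i$ is a simple normal crossing divisor. Remove from $\DD_i$ its intersections with the other components, and let $H_i\le G$ be the image of the fundamental group of a punctured tubular neighborhood of what remains. Then $H_i$ is finitely generated, and its center contains a meridian $z_i$ of $\DD_i$.

Let $f\co X\to C$ be a surjective morphism onto a smooth curve, with connected general fiber $F$. Make $C$ an orbifold by weighting each point with the greatest common divisor of the multiplicities in its fiber. We call $f$ a \emph{pencil} if this orbifold is hyperbolic. Writing $Q_f$ for the orbifold fundamental group, we have an exact sequence~\cite{CKO2003,ACM2013}
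\[\pi_1(F)\to G\to Q_f\to1.\]
So the kernel $K_f$ of $G\to Q_f$ is finitely generated. Up to isomorphism of the base, there are finitely many pencils~\cite[Proposition 2.8]{CS2008}. The maps $G\to Q_f$ will be the surjections in Theorem~\ref{t:rigid}.

Put $V_f=\Hom(Q_f,\R)\subseteq\Hom(G,\R)$. If $f_1$ and $f_2$ are distinct pencils, then a general fiber of $f_1$ dominates the base of $f_2$. Hence $K_{f_1}$ has finite index image in $Q_{f_2}$, and $V_{f_1}\cap V_{f_2}=0$. A nonzero character $\chi\co G\to\R$ will be called \emph{generic} if it lies in no $V_f$.

\begin{lem}\label{l:generic}
Let $\chi$ be generic.
\begin{enumerate}
\item There are a finite set $R\subseteq G'$ and a finitely generated monoid $\MM\subseteq\{\chi\le0\}$ such that the elements $u^{-1}ru$, for $r\in R$ and $u\in\MM$, generate $G'$.
\item There are $g_1,\ldots,g_p\in G$ with $\chi(g_j)<0$ such that for every $w\in G'$, the element $[\cdots[[w,g_1],g_2],\ldots,g_p]$ has finite order in $G'/G''$.
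\end{enumerate}
\end{lem}

\begin{proof}
Rogov~\cite[Theorem A]{Rogov2024}, extending a theorem of Delzant~\cite{Delzant2010}, proved that a nonzero character represents a point of the Bieri--Neumann--Strebel invariant of $G$ if and only if it lies in no $V_f$. This applies to both $\chi$ and $-\chi$. Part (1) is then the original definition of that invariant~\cite{BNS1987}.

For (2), consider $(G'/G'')\otimes\bC$, which is a finitely generated module over $\bC[G/G']$. Apart from the trivial character, its support consists of the characters $\xi\co G\to\bC^*$ with $H^1(G,\bC_\xi)\ne0$. By Arapura's theorem, in the form of~\cite[Theorem 1]{ACM2013}, each such $\xi$ is trivial on some $K_f$ or belongs to a finite set of torsion characters. For each pencil $f$, choose $g_f\in K_f$ with $\chi(g_f)<0$. Choose also $g_0$ in the kernel of all these torsion characters, with $\chi(g_0)<0$. Then $(g_0-1)\prod_f(g_f-1)$ vanishes on the support, so that some power of it annihilates the module.
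\end{proof}

The next lemma is a form of the isotropic subspace theorem of Bauer and Catanese~\cite{Bauer1997,Catanese2000} which keeps track of the meridians.

\begin{lem}\label{l:isotropic}
Let $\chi,\beta\co G\to\R$ be linearly independent characters, with $\chi$ generic. Suppose that a homomorphism $\theta\co G'\to\R$ satisfies
\[\theta([h,k])=\beta(h)\chi(k)-\beta(k)\chi(h)\quad\text{for all }h,k\in G.\]
Let $N$ be the normal closure of those $z_i$ for which $\theta([H_i,H_i])\ne0$. Then $\theta$ does not vanish on $G'\cap N$.
\end{lem}

\begin{proof}
The homomorphism $\theta$ is invariant under conjugation, and it transgresses to $\pm\chi\cup\beta\in H^2(G/G',\R)$. By the five-term exact sequence, $\chi\cup\beta$ vanishes in $H^2(G,\R)$, and hence in $H^2(X,\R)$.

We use Deligne's bigrading $H^1(X,\bC)=I^{1,0}\oplus I^{0,1}\oplus I^{1,1}$. Here $I^{1,0}$ is the space of holomorphic $1$--forms on $\bar X$, the space $I^{0,1}$ is its conjugate, $I^{1,1}$ is defined over $\R$, and $I^{1,0}\oplus I^{1,1}$ is the space of logarithmic $1$--forms. Write
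\[\chi=a+\bar a+c_1,\qquad\beta=b+\bar b+c_2\]
accordingly. The cup product respects bigradings, and logarithmic $2$--forms inject into cohomology~\cite{Deligne1971}. The components of $\chi\cup\beta$ of types $(2,\ast)$ therefore give the identity of forms $(a+c_1)\wedge(b+c_2)=0$.

Suppose these two forms are linearly independent. The logarithmic Castelnuovo--de Franchis theorem~\cite{Bauer1997} says that they are pulled back from logarithmic forms on a curve $C$, by a surjective morphism $f\co X\to C$ with connected general fiber. A curve with two independent logarithmic forms is hyperbolic, so $f$ is a pencil. As $f^*$ respects bigradings, we get $\chi\in V_f$, a contradiction.

Thus $b=\lambda a$ and $c_2=\lambda c_1$ for some $\lambda\in\bC$. Since $\chi$ and $\beta$ are independent, $\lambda$ is not real, and so $c_1=c_2=0$. Hence $\chi$ and $\beta$ come from $\bar X$, where their cup product is a nonzero multiple of $e=[\sqrt{-1}\,a\wedge\bar a]$. Note that $e\ne0$ and $e^2=0$. Moreover, $\theta([H_i,H_i])=0$ if and only if $\chi$ and $\beta$ are dependent on $\DD_i$, which happens if and only if $a$ restricts to zero on $\DD_i$. Let $\DD^0$ be the union of these components, so that $G/N=\pi_1(\bar X\setminus\DD^0)$.

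Assume that $\theta$ vanishes on $G'\cap N$. Then it descends to $(G/N)'$, and the first paragraph shows that $e$ vanishes on $\bar X\setminus\DD^0$. So $e$ is a real combination of components of $\DD^0$, and the intersection form on $\DD^0$ is not negative definite. Let $A$ be the quotient of the Albanese variety of $\bar X$ by the images of the Jacobians of the components of $\DD^0$. The map $\bar X\to A$ contracts these components, and $a$ is pulled back from $A$. Curves contracted by a generically finite morphism have a negative definite intersection form, so the image of $\bar X$ is a curve. Its Stein factorization $f\co\bar X\to\bar C$ has a base of positive genus, from which $a$ is pulled back. By Zariski's lemma, $\DD^0$ contains a whole fiber. Hence $f(X)$ is noncompact, and $f|_X$ is a pencil with $\chi\in V_f$. This is again a contradiction.
\end{proof}

For a pencil $f$, let $N_f\le K_f$ be the normal closure in $G$ of the loops around the punctures of $F$. The group $G$ acts on the finite dimensional space $E_f=\Hom(K_f/N_f,\R)$ by $(g\cdot v)(k)=v(g^{-1}kg)$.

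\begin{lem}\label{l:monodromy}
Let $f$ be a pencil.
\begin{enumerate}
\item The group $N_f$ is normally generated by elements each of which centralizes a finitely generated subgroup of $G$ with finite index image in $Q_f$.
\item The $G$--module $E_f$ is semisimple, and every vector with a bounded $G'$--orbit has a bounded $G$--orbit.
\end{enumerate}
\end{lem}

\begin{proof}
After blowing up points of $\DD$, we may extend $f$ to $\bar X\to\bar C$. A loop around a puncture of $F$ is a meridian of a component $\DD_i$ which dominates $\bar C$. The image of $H_i$ in $Q_f$ then has finite index, and this gives (1).

The space $E_f$ is a subrepresentation of the monodromy representation on $H^1(\bar F,\R)$, where $\bar F$ is the closure of $F$. By Deligne's semisimplicity theorem~\cite[4.2.6 and 4.2.9]{Deligne1971}, the Zariski closure of the image of $G$ in $\operatorname{GL}(E_f)$ has a semisimple identity component $\mathbf{H}$. In particular, $E_f$ is semisimple. The vectors with bounded $G'$--orbit form a $G$--submodule, on which $G'$ preserves an inner product. The Zariski closure of the image of $G'$ contains $[\mathbf{H},\mathbf{H}]=\mathbf{H}$. Hence a finite index subgroup of $G$ preserves this inner product.
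\end{proof}

\section{Rescaling near the fixed point}\label{s:rescale}
In this section and the next, $G$ is as in Section~\ref{s:pencil}, and it acts on $[0,1)$ by $C^\infty$ diffeomorphisms with no global fixed point in $(0,1)$. Every orbit in $(0,1)$ accumulates at $0$. Therefore, \emph{a normal subgroup which fixes a neighborhood of $0$ pointwise acts trivially}. Germs are always taken at $0$.

We may assume that $Dg(0)=1$ for all $g\in G$, by a trick of Muller and Tsuboi~\cite{Tsuboi1984}. Namely, conjugate the action by a homeomorphism which is a diffeomorphism of $(0,1)$ and equals $u(x)=e^{-1/x}$ near $0$. The germ of $g$ becomes $x/(1-x\log(g(u)/u))$, which is smooth and has derivative $1$ at $0$.

Put $\Delta g(x)=g(x)-x$. The mean value theorem gives
\begin{align}
\Delta(gh)(x)&=\Delta g(x)+Dg(\xi)\,\Delta h(x),\label{e:prod}\\
\Delta h(gx)&=Dg(\xi')\,\Delta(g^{-1}hg)(x),\label{e:conj}
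\end{align}
where $\xi$ lies between $x$ and $hx$, and $\xi'$ lies between $x$ and $g^{-1}hgx$. Fix a finite symmetric generating set $S$ of $G$, and define
\[d(x)=\max_{s\in S}\Delta s(x),\qquad\chi_x(g)=\Delta g(x)/d(x)\qquad(0<x<1).\]
All estimates below concern small $x$, and their constants may depend on the action and on the group elements involved. We have $0<d(x)=o(x)$ and $\Delta g=O(d)$. If $x\to0$ and $y-x=O(d(x))$, then $d(y)/d(x)\to1$ and $\chi_y(g)-\chi_x(g)\to0$.

Let $\LL$ be the set of pointwise limits of $\chi_{x_n}$ along sequences $x_n\to0$. By~\eqref{e:prod}, each $\chi\in\LL$ is a character with $\max_S\chi=1$. The set $\LL$ is nonempty, compact and connected, as it is the limit set of a bounded continuous path in $\R^S$.

The map $x\mapsto x+d(x)=\max_{s\in S}s(x)$ is a homeomorphism of $[0,1)$. We call the backward orbit $x_0>x_1>\cdots$ of a point $x_0>0$ its \emph{descending sequence}. It converges to $0$, and $x_i=s_ix_{i+1}$ for some $s_i\in S$. Since $d(x_i)\ge\Delta s_i(x_i)=s_i(x_i)-s_i(x_{i+1})$, we have
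\begin{equation}\label{e:descend}
d(x_i)\ge\bigl(Ds_i(x_{i+1})-Cd(x_{i+1})\bigr)\,d(x_{i+1}),\qquad\sum_{i\ge1}d(x_i)=x_0.
\end{equation}

Recall Kopell's Lemma: if two $C^2$ diffeomorphisms of a half-open interval commute, and the first has no interior fixed point, then the second is trivial or has no interior fixed point. Recall also H\"older's Theorem, that a group acting freely on an open interval is abelian. Both are proved in~\cite{Navas2011}.

\begin{lem}\label{l:kopell}
Let $z\in G$.
\begin{enumerate}
\item If $z$ commutes with $h$ and $k$, then no point is moved by both $z$ and $[h,k]$.
\item Let $H\le G$ be a finitely generated subgroup whose germs commute with the germ of $z$. If every $\chi\in\LL$ satisfies $\chi(H)\ne0$ and $\chi(z)=0$, then $z$ has trivial germ.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $J$ be a component of the complement of $\Fix(z)$. If $h$ moved the left endpoint of $J$, then by Kopell's Lemma $z$ would be trivial on the component of the complement of $\Fix(h)$ containing that point. This is absurd. So $h$ and $k$ preserve $J$, and they commute there by Kopell's Lemma and H\"older's Theorem.

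(2) Define $d_H$ and descending sequences using a finite symmetric generating set of $H$. The hypotheses give $d_H>0$ near $0$ and $\Delta z=o(d_H)$. By~\eqref{e:conj} and~\eqref{e:descend}, for small $x_0$ we have
\[\frac{\abs{\Delta z(x_i)}}{d_H(x_i)}\le\bigl(1+Cd_H(x_{i+1})\bigr)\frac{\abs{\Delta z(x_{i+1})}}{d_H(x_{i+1})}.\]
The product of the factors $1+Cd_H(x_{i+1})$ converges, so $\Delta z(x_0)=0$.
\end{proof}

Consider now an arbitrary sequence $x_n\to0$ with $\chi_{x_n}\to\chi$, and an integer $M\ge1$. Put $d_n=d(x_n)$, and use the coordinate $t=(x-x_n)/d_n$. Unless another domain is specified, estimates in rescaled coordinates are uniform on bounded sets. We say that a sequence of functions $u_n$ is \emph{almost polynomial} if
\[u_n=(1+o(1))P_n(t)+O(d_n^M)\]
for some polynomials $P_n$ of bounded degree. Suppose such a sequence is $O(\eta_n)$ on some fixed nondegenerate interval, where $\eta_n\ge d_n^M$. Then it is $O(\eta_n)$ on every bounded set, by the equivalence of norms in finite dimension. If moreover $\eta_n/d_n^M\to\infty$, then a subsequence of $u_n/\eta_n$ converges to a polynomial.

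The following lemma straightens one element of $G$, by the standard approximation of a map near the identity by a flow.

\begin{lem}\label{l:flow}
Let $g\in G$ satisfy $\chi(g)\ne0$. There are coordinates $\tau=\tau_n(t)$, converging to $t$ in $C^\infty$ on bounded sets, with the following properties. If $h_n$ denotes $h\in G$ written in the coordinate $\tau_n$, then:
\begin{enumerate}
\item $h_n(\tau)\to\tau+\chi(h)$ in $C^\infty$;
\item the sequences $h_n-\id$ and $\log Dh_n$ are almost polynomial;
\item $\log Dg_n=O(d_n^M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\epsilon=\sqrt{d_n}$, $u=\epsilon t$ and $\lambda=Dg(x_n)$, so that $\lambda\to1$. For bounded $t$, Taylor's formula expresses $g$ in the coordinate $u$ as
\[\lambda u+\sum_{j=1}^{2M}\epsilon^jP_j(u)+O(\epsilon^{2M+1}),\]
with the error measured in $C^1$. Here $P_1=\chi_{x_n}(g)+\frac12D^2g(x_n)u^2$, and $P_j=D^{j+1}g(x_n)u^{j+1}/(j+1)!$ for $j\ge2$.

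We look for a vector field $(\log\lambda)u+\sum_{j=1}^{2M}\epsilon^jU_j(u)$ whose time-one map has the same expansion. Treat $\epsilon$ as a parameter. By variation of constants, the coefficient of $\epsilon^j$ in the time-one map is
\[\int_0^1\lambda^{1-\sigma}U_j(\lambda^\sigma u)\,d\sigma\]
plus a polynomial determined by $\lambda,U_1,\ldots,U_{j-1}$. This integral operator is diagonal on monomials and tends to the identity. So we can solve successively for polynomials $U_j$, with degrees and coefficients bounded independently of $n$. In the coordinate $t$, we obtain a polynomial vector field $W_n$ of bounded degree which converges to the constant $\chi(g)$. Its time-one map agrees with $g$ up to $O(d_n^M)$ in $C^1$.

Define $\tau_n=\chi(g)\int_0^tdt/W_n$. In the coordinate $t$, each $h\in G$ converges to $t+\chi(h)$, and it agrees with its Taylor polynomial of degree $M$ up to $O(d_n^M)$ in $C^1$. This gives (1) and the first half of (2). Computing the right hand side in the coordinate $t$, we have
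\[Dh_n-1=\frac{Dh\cdot W_n-W_n\circ h}{W_n\circ h}.\]
The denominator tends to $\chi(g)$. The numerator is a polynomial of bounded degree up to $O(d_n^M)$, and for $h=g$ it is $O(d_n^M)$, since a flow preserves its own vector field.
\end{proof}

\begin{lem}\label{l:flat1}
Suppose $x_n\to0$ and $\chi_{x_n}$ converges to a generic character $\chi$. Then $\Delta w(x_n)=O(d_n^{M+1})$ for every $w\in G'$ and every $M$.
\end{lem}

\begin{proof}
Otherwise, we may assume $\abs{\Delta w(x_n)}/d_n^{M+1}\to\infty$ for some $w$ and $M$. Choose $g$ with $\chi(g)\ne0$, apply Lemma~\ref{l:flow}, and put
\[\eta_n=\max_{s\in S}\,\sup_{\abs{\tau}\le1}\abs{\log Ds_n(\tau)}.\]
If $\eta_n=O(d_n^M)$ along a subsequence, then each $s_n$ is within $O(d_n^M)$ of a translation. This would give $w_n-\id=O(d_n^M)$, contrary to our assumption. So $\eta_n/d_n^M\to\infty$.

Pass to a subsequence. By the chain rule, for every $h\in G$ the functions $\eta_n^{-1}\log Dh_n$ converge to a polynomial $Z_h$, and
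\[Z_{hk}(\tau)=Z_h(\tau+\chi(k))+Z_k(\tau).\]
These polynomials have bounded degree and are not all zero. Let $m$ be their largest degree, and let $\beta(h)$ be the coefficient of $\tau^m$ in $Z_h$. Then $\beta$ is a nonzero character. Since $Z_g=0$, it is independent of $\chi$.

Writing $P_h(\tau)=\int_0^\tau Z_h$, we have
\[h_n(\tau)=\tau+h_n(0)+\eta_nP_h(\tau)+o(\eta_n).\]
Comparing $h_nk_n$ with $k_nh_n$, we find that
\begin{equation}\label{e:comm}
\frac{[h,k]_n(\tau)-\tau}{\eta_n}\to P_h(\tau+\chi(k))-P_h(\tau)-P_k(\tau+\chi(h))+P_k(\tau).
\end{equation}
So for every $v\in G'$, the functions $(v_n-\id)/\eta_n$ converge to a polynomial $Y_v$ of degree at most $m$, which is additive in $v$. Let $\theta(v)$ be its coefficient of $\tau^m$. By~\eqref{e:comm}, the homomorphism $\theta$ satisfies the hypothesis of Lemma~\ref{l:isotropic}. Let $N$ be as in that lemma.

Suppose $\theta([h,k])\ne0$ for some $h,k\in H_i$. On a compact interval where $Y_{[h,k]}$ has no zero, $[h,k]_n$ moves every point for large $n$. By Lemma~\ref{l:kopell}(1), the almost polynomial sequence $(z_i)_n-\id$ vanishes on this interval, so it is $O(d_n^M)$ on every bounded set. The same estimate follows for each element of $N$. Hence $\theta$ vanishes on $G'\cap N$, which contradicts Lemma~\ref{l:isotropic}.
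\end{proof}

\begin{lem}\label{l:flat2}
Suppose $\LL\subseteq V_f$ for a pencil $f$. Then every element of $N_f$ has trivial germ, and $\Delta w=O(d^3)$ for every $w\in[G,K_f]$.
\end{lem}

\begin{proof}
The first assertion follows from Lemmas~\ref{l:monodromy}(1) and~\ref{l:kopell}(2). Put $K=K_f$, and let $T$ be a finite generating set of $K$. Suppose $\abs{\Delta w(x_n)}/d_n^3\to\infty$ for some $w\in[G,K]$ and $x_n\to0$. We may assume $\chi_{x_n}\to\chi$, and we apply Lemma~\ref{l:flow} with $M=2$ and some $g$. Put
\[\zeta_n=\max_{s\in S,\,k\in T}\,\sup_{\abs{\tau}\le1}\abs{[s,k]_n(\tau)-\tau}.\]
These commutators normally generate $[G,K]$, so $\zeta_n/d_n^2\to\infty$. After passing to a subsequence, $(v_n-\id)/\zeta_n$ converges to a polynomial $Y_v$ for every $v\in[G,K]$. These polynomials are additive in $v$, have bounded degree, are not all zero, and satisfy $Y_{h^{-1}vh}(\tau)=Y_v(\tau+\chi(h))$. Their coefficient of largest degree is a nonzero, conjugation invariant homomorphism $\theta\co[G,K]\to\R$.

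We claim that $\log Dk_n=O(\zeta_n)$ for each $k\in K$. If not, then $\eta_n=\sup_{\abs{\tau}\le1}\abs{\log Dk_n}$ satisfies $\eta_n/\zeta_n\to\infty$ along a subsequence. Along a further subsequence, $k_n(\tau)=\tau+k_n(0)+\eta_nP(\tau)+o(\eta_n)$ for a nonconstant polynomial $P$. As $g_n$ is within $o(\eta_n)$ of a translation, $([k,g]_n-\id)/\eta_n$ tends to $P(\tau+\chi(g))-P(\tau)\ne0$. This contradicts $[k,g]_n-\id=O(\zeta_n)$.

For $k,l\in K$, we have $\chi(k)=\chi(l)=0$. So $k_n-\id$ and $l_n-\id$ tend to zero, and their derivatives are $O(\zeta_n)$ by the claim. It follows that $k_nl_n-l_nk_n=o(\zeta_n)$. Thus $\theta$ vanishes on $K'$, and by the first assertion it vanishes on $[G,K]\cap K'N_f$. It therefore defines a nonzero invariant functional on the span of the image of $[G,K]$ in $(K/K'N_f)\otimes\R=E_f^*$. This span is generated by the vectors $h\cdot e-e$, with $h\in G$ and $e\in E_f^*$. Since $E_f^*$ is semisimple, it has no nonzero invariant functional, and we have a contradiction.
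\end{proof}

\section{Forcing a normal subgroup to act trivially}
We now show that the small elements found in Section~\ref{s:rescale} do not move any point.

\begin{lem}\label{l:abelian}
If $\LL$ contains a generic character $\chi$, then $G'$ acts trivially.
\end{lem}

\begin{proof}
\emph{Step 1: $\LL=\{\chi\}$.} Regard characters as points of $\R^S$, and choose a compact ball $\mathcal B$ around $\chi$ which misses every $V_f$. Choose $g\in S$ with $\chi(g)=-1$. Call $x$ \emph{good} if $\Delta g(x)<0$ and
\[q(x)=\bigl(\Delta s(x)/\abs{\Delta g(x)}\bigr)_{s\in S}\in\mathcal B.\]
At small good points, $\abs{\Delta g}$ is comparable to $d$. Every limit of $\chi_x$ along good points is generic. So Lemma~\ref{l:flat1} gives $\Delta[s,g](x)=O(d(x)^2)$, uniformly over small good $x$. Since $g^{-1}sg=s[s,g]$, formulas~\eqref{e:prod} and~\eqref{e:conj} yield
\[\Delta s(gx)=Dg(x)\Delta s(x)+O(d(x)^2),\]
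and hence $\abs{q(gx)-q(x)}\le C(x-gx)$.

Take $x$ small, with $q(x)$ close to $\chi$. By induction, all the points $g^lx$ with $l\ge0$ are good and satisfy $\abs{q(g^lx)-q(x)}\le Cx$. They converge to a zero of $d$, and so to $0$. Every point of $(0,x)$ lies between two consecutive ones. Therefore each element of $\LL$ is a positive multiple of a vector within $Cx$ of $q(x)$. Letting $x\to0$ with $q(x)\to\chi$, we get $\LL=\{\chi\}$. In particular, $\Delta h=(\chi(h)+o(1))d$ for each $h\in G$, and Lemma~\ref{l:flat1} gives
\begin{equation}\label{e:flat}
\Delta w=O(d^{M+1})\quad\text{for all }w\in G'\text{ and all }M.
\end{equation}

\emph{Step 2: the elements of $R$ have trivial germs.} Here $R$, $\MM$ and $g_1,\ldots,g_p$ are given by Lemma~\ref{l:generic}. Put $\rho=\max_{r\in R}\abs{\Delta r}/d$, which tends to zero at $0$. If $\rho$ does not vanish identically near $0$, then there are arbitrarily small $x_0$ with
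\[\rho_0:=\rho(x_0)=\max_{(0,x_0]}\rho>0.\]
The following estimates hold on $(0,x_0]$, with constants independent of $x_0$.

Let $w\in G'$. Applying Lemma~\ref{l:generic}(1) to $gwg^{-1}$, we write $w$ as a product of elements $h^{-1}r^{\pm1}h$ with $r\in R$ and $\chi(h)\le-1$. Each of these finitely many $h$ moves small points to the left. So~\eqref{e:prod} and~\eqref{e:conj} give $\Delta w=O(\rho_0d)$. Now apply the mean value theorem on $[x-\sqrt{\rho_0}\,d(x),x]$, and use that $D^2w$ is bounded. We see that $Dw=1+O(\sqrt{\rho_0})$ within distance $\sqrt{\rho_0}\,d(x)$ of any $x\le x_0$. By~\eqref{e:prod},
\begin{equation}\label{e:additive}
\Delta(vw)=\Delta v+\Delta w+O(\rho_0^{3/2}d)\quad\text{for }v,w\in G'.
\end{equation}

Fix $r\in R$, and put $w_0=r$ and $w_j=[w_{j-1},g_j]$. Since $w_p$ has finite order in $G'/G''$, we get $\Delta w_p=O(\rho_0^{3/2}d)$ from~\eqref{e:additive}. We claim that for $0<\kappa\le1/2$,
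\[\Delta w_j=O(\rho_0^{1+\kappa}d)\quad\text{implies}\quad\Delta w_{j-1}=O(\rho_0^{1+\kappa/2}d).\]
Write $w=w_{j-1}$ and $h=g_j$, so that $h^{-1}wh=ww_j$. By~\eqref{e:conj} and~\eqref{e:additive},
\[\Delta w(x)=\frac{\Delta w(hx)}{Dh(x)}+O(\rho_0^{1+\kappa}d(x)).\]
The intervals $[h^{l+1}x,h^lx]$ have disjoint interiors, and lengths comparable to $d(h^lx)$. Hence $\sum_{l\ge0}d(h^lx)\le C$. The usual bounded distortion estimate shows that $Dh^l(x)$ is comparable to $d(h^lx)/d(x)$, uniformly in $l$ and $x$. Iterating the last display, we obtain
\[\frac{\abs{\Delta w(x)}}{d(x)}\le C\,\frac{\abs{\Delta w(h^lx)}}{d(h^lx)}+Cl\rho_0^{1+\kappa}\quad\text{for all }l\ge0.\]
There is some $l\le\rho_0^{-\kappa/2}$ with $d(h^lx)\le C\rho_0^{\kappa/2}$. For this $l$, the second term is $O(\rho_0^{1+\kappa/2})$, and the first is $O(\rho_0^2)$ by~\eqref{e:flat} with $M\ge4/\kappa$. This proves the claim.

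Applying the claim $p$ times and evaluating at $x_0$, we get $\rho_0\le C\rho_0^{1+2^{-p-1}}$. This is false for small $x_0$.

\emph{Step 3.} Since $R$ normally generates $G'$, the germs of $G$ commute. By Lemma~\ref{l:kopell}(2), each element of $\ker\chi$ has trivial germ. So for small $\delta$, the set $R$ fixes $[0,\delta]$ pointwise, and each of the finitely many generators of $\MM$ maps $[0,\delta]$ into itself. Lemma~\ref{l:generic}(1) shows that $G'$ fixes $[0,\delta]$ pointwise. Being normal, it acts trivially.
\end{proof}

\begin{lem}\label{l:pencil}
If $\LL\subseteq V_f$ for a pencil $f$, then $K_f$ acts trivially.
\end{lem}

\begin{proof}
Let $T$ be a finite symmetric generating set of $K_f$, and identify $E=E_f$ with a subspace of $\R^T$ by restriction. This subspace is cut out by finitely many equations $v(k_1)+\cdots+v(k_l)=0$, where $k_j\in T$ and $k_1\cdots k_l\in N_f$. By Lemma~\ref{l:flat2}, these words have trivial germs. Let $E_b\subseteq E$ be the submodule of vectors with bounded $G$--orbit, with an invariant norm $\norm{\cdot}$. By semisimplicity, there is a linear map $\pi\co\R^T\to E_b$ whose restriction to $E$ is an equivariant projection.

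Put $y(x)=(\Delta k(x))_{k\in T}$ and $\rho=\abs{y}/d$. Then $\rho$ tends to zero at $0$, since $\LL\subseteq V_f$. It suffices to show that $\rho$ vanishes near $0$. If it does not, there are arbitrarily small $x_0$ with $\rho_0:=\rho(x_0)=\max_{(0,x_0]}\rho>0$.

Let $(x_i)$ be the descending sequence of $x_0$. We claim that for $x=x_{i+1}$ and $s=s_i$,
\begin{equation}\label{e:step}
\norm{\pi y(sx)}\le Ds(x)\norm{\pi y(x)}+C\rho_0d(x)^2,
\end{equation}
with $C$ independent of $i$ and $x_0$. Put $y^s=(\Delta(s^{-1}ks)(x))_{k\in T}$. By~\eqref{e:prod} and~\eqref{e:conj}, we have $y(sx)=Ds(x)y^s+O(\abs{y(x)}^2)$. So we need only show
\[\norm{\pi y^s}=\norm{\pi y(x)}+O(\rho_0d(x)^2).\]
If $d(x)\le\rho_0$, this holds because $y^s=y(x)+O(d(x)^3)$, by Lemma~\ref{l:flat2}. Suppose $d(x)>\rho_0$. The interval $[x,sx]\subseteq(0,x_0]$ has length $d(x)$, and $y=O(d(x)^2)$ on it. By the mean value theorem and the bound on $D^2k$, each $k\in T$ satisfies $Dk=1+O(d(x))$ within distance $d(x)$ of $x$. So for each fixed word in $T$, formula~\eqref{e:prod} gives
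\[\Delta(k_1\cdots k_l)(x)=\Delta k_1(x)+\cdots+\Delta k_l(x)+O(\rho_0d(x)^2).\]
Apply this to the words which cut out $E$, and to words representing the elements $s^{-1}ks$. We find $v\in E$ such that $y(x)=v$ and $y^s=s\cdot v$, both up to $O(\rho_0d(x)^2)$. Since $\norm{\pi(s\cdot v)}=\norm{\pi v}$, the claim follows.

Dividing~\eqref{e:step} by~\eqref{e:descend}, we get
\[\frac{\norm{\pi y(x_i)}}{d(x_i)}\le\frac{\norm{\pi y(x_{i+1})}}{d(x_{i+1})}+C\rho_0d(x_{i+1}).\]
Summing over $i$ and using $\rho(x_i)\to0$, we conclude that $\norm{\pi y(x_0)}\le Cx_0\abs{y(x_0)}$.

Now let $x_0\to0$ through such points, so that $\chi_{x_0}\to\chi$ and $y(x_0)/\abs{y(x_0)}\to v$. Then $\abs v=1$ and $\pi v=0$, and $v\in E$ by~\eqref{e:prod}. For each $h\in G$, formulas~\eqref{e:prod} and~\eqref{e:conj} give $y(hx_0)/\abs{y(x_0)}\to h\cdot v$. If $\chi(h)<0$ then $hx_0<x_0$ eventually, and so $\abs{h\cdot v}\le1$ by the choice of $x_0$. The set $\{\chi<0\}$ contains a coset of $G'$, so the $G'$--orbit of $v$ is bounded. By Lemma~\ref{l:monodromy}(2) we have $v\in E_b$. Thus $v=\pi v=0$, a contradiction.
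\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
If $\LL$ contains a generic character, apply Lemma~\ref{l:abelian}. Otherwise, the connected set $\LL$ is covered by the finitely many subspaces $V_f$. These meet pairwise only at $0\notin\LL$. So $\LL$ lies in one of them, and Lemma~\ref{l:pencil} applies.
\end{proof}

\section{Returning to the real line}
Suppose a quasi-projective group $G$ acts on $\R$ through $\DiffR$ with a global fixed point. Each component of $\R\setminus\Fix(G)$ has a finite endpoint, and adding this endpoint gives a copy of $[0,1)$. By Theorem~\ref{t:rigid}, the subgroup
\[G_\ast=G'\cap\bigcap_fK_f\]
acts trivially. Note that $G_\ast$ does not depend on the action.

\begin{proof}[Proof of Corollary~\ref{c:raag}]
Right-angled Artin groups act faithfully and smoothly on $\R$ fixing a half-line pointwise~\cite{BKK2016}, so (1) implies (2). If $H$ is a finite index subgroup as in (2), then $H_\ast=1$. So $H$ embeds into $H/H'\times\prod_fQ_f$, where $f$ ranges over the pencils for $H$, and (3) follows. Finally, (3) implies (1) because orientable surface groups embed into right-angled Artin groups~\cite{CW2004}.
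\end{proof}

Let $\Gamma$ be the pure mapping class group of the five-punctured sphere. It is the fundamental group of the moduli space $M_{0,5}$, and so it is quasi-projective. The pure braid group $P_n$ is the product of $\Z$ and the pure mapping class group of the $(n+1)$--punctured sphere. In particular, $P_4\cong\Z\times\Gamma$. We refer to~\cite{FM2012} for the standard facts on mapping class groups used below.

\begin{proof}[Proof of Corollary~\ref{c:fixed}]
Replacing $G$ by a subgroup, we may assume that it has finite index in $\Gamma$ or is a torsion-free lattice in $\PU(m,1)$. Then $G$ is quasi-projective (see~\cite{Mok2012} for nonuniform lattices) and nonabelian. It is not a hyperbolic $2$--orbifold group, since it contains $\Z^2$ or has cohomological dimension at least three. Hence $G'$ and all the $K_f$ are nontrivial. To see that $G_\ast\ne1$, it is enough to know that any two nontrivial normal subgroups of $G$ intersect nontrivially.

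In a lattice, such subgroups are Zariski dense, so they cannot commute. In the case $G\le\Gamma$, let $F$ be the intersection of $G$ with the point-pushing subgroup $F_3\le\Gamma$. The group $\Gamma$ acts faithfully on $F_3$ by conjugation, and roots in $F_3$ are unique, so $F$ has trivial centralizer. Thus every nontrivial normal subgroup of $G$ meets $F$ nontrivially. Finally, two nontrivial normal subgroups of a free group intersect nontrivially.
\end{proof}

Theorem~\ref{t:main} and Corollary~\ref{c:mcg} will follow from a single statement.

\begin{thm}\label{t:product}
The group $\Gamma\times\Gamma$ does not virtually embed into $\DiffR$.
\end{thm}

\begin{proof}
Suppose $G_1\times G_2\le\DiffR$, where $G_1$ and $G_2$ have finite index in $\Gamma$. By H\"older's Theorem, some nontrivial $w\in G_2$ has a fixed point. Let $x$ be a boundary point of $\Fix(w)$. We have just seen that $(G_1)_\ast\ne1$, so $G_1$ has no global fixed point, and some $h\in G_1$ moves $x$.

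Suppose $h$ has a fixed point. Then the component $J$ of $\R\setminus\Fix(h)$ containing $x$ has a finite endpoint. The element $w$ commutes with $h$ and fixes $x$, so it is trivial on $J$ by Kopell's Lemma. This contradicts the choice of $x$.

Hence $\R/\langle h\rangle$ is a smooth circle. The group $G_2$ acts on it by $C^\infty$ diffeomorphisms, and this action is faithful because $G_2\cap\langle h\rangle=1$. As the five-punctured sphere has complexity two, this contradicts~\cite[Theorem 1.2]{BKK2019}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:mcg}]
A surface $\Sigma$ of complexity at least five contains two disjoint essential subsurfaces $\Sigma_1$ and $\Sigma_2$, each a five-holed sphere or a two-holed torus. Each $\Mod(\Sigma_i)$ receives a homomorphism from $P_4$ with central kernel; for the torus, this comes from the Birman--Hilden embedding of $B_4$. The map $\Mod(\Sigma_1)\times\Mod(\Sigma_2)\to\Mod(\Sigma)$ also has central kernel. Since $\Gamma$ has trivial center, $\Gamma\times\Gamma$ embeds into the pure mapping class group of $\Sigma$.

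The eight-punctured sphere gives $\Gamma\times\Gamma\le P_7\le B_n$ for $n\ge7$. The twice-punctured surface of genus two gives $\Gamma\times\Gamma\le\Aut(F_4)$. The latter group embeds into $\Aut(F_n)$ for $n\ge4$ and into $\Out(F_n)$ for $n\ge5$. In each case, Theorem~\ref{t:product} applies.
\end{proof}

\end{document}
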